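# Exact error bounds and quadratic convergence for degenerate semidefinite programs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We attach to every feasible semidefinite system a canonical symmetric matrix with rational eigenvalues, its *weight matrix*. It gives the exact exponent of the error bound and the exact ramification index of the central path. It also yields a polynomial-size reformulation of the optimality conditions that always satisfies a Lipschitz error bound. As a consequence, every primal–dual strictly feasible semidefinite program can be solved with Q-quadratic convergence at polynomial cost per step, without strict complementarity, nondegeneracy or uniqueness. For nuclear-norm regularization, we determine the exact exponent in Tseng's error bound on every instance and, for least-squares loss, the exact rate of the proximal gradient method.

## 1. Introduction

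Answering a question of Tseng, Zhou and So [1] proved a Lipschitz error bound for nuclear-norm regularized problems under strict complementarity, and showed that it can fail otherwise. The same hypothesis underlies the classical local convergence theory of semidefinite programming (SDP). This paper determines what happens without it.

**Previous results.** Let $n$ be the matrix order and $m$ the number of constraints.

- *Error bounds.* Sturm [2] proved that a linear matrix inequality (LMI) of singularity degree $d$ has a Hölder error bound with exponent $2^{-d}$. This is sharp in the worst case, but not instance by instance. Later work relates $d$ to eigenvalue decay [3], finds exact alternating-projection rates in special cases [4], and makes the constants explicit [5].
- *Central path.* Under strict complementarity the path is analytic at $\mu=0$ [6]. In general, Basu and Mohammad-Nezhad [7] showed that it is analytic in $\mu^{1/\rho}$ for some $\rho\le 2^{O(m^2+n^2m+n^4)}$.
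- *Local convergence.* The classical superlinear results assume strict complementarity [8, 9]. Mohammad-Nezhad, Sampourmahani and Terlaky [10] replace it by a uniform predictor regularity assumption. They also need an admissible exponent $\rho$ and derivatives of order at least $\rho$. Iterative refinement [11] converges quadratically in its outer iterations, but each of these calls an SDP solver.
- *Nuclear norm.* Sufficient conditions for a Lipschitz bound appear in [1, 12]. Quadratic growth at a unique minimizer is characterized in [13].

**New results.**

1. We give a formula for the exact error-bound exponent of every feasible LMI. The possible values are $1$ and all rationals in $(0,\frac12]$ (Theorems 1 and 2).
2. We identify the ramification index of the central path and prove the sharp bound $\rho\le2^{n-2}$ (Theorem 3).
3. Every primal–dual strictly feasible SDP has a lifted optimality system with a Lipschitz error bound. A single algorithm, with polynomial cost per step, converges Q-quadratically on all such SDPs (Theorems 4 and 5).
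4. For nuclear-norm regularization, we give a necessary and sufficient condition for Tseng's error bound, the exact exponent when it fails, and matching convergence rates (Theorem 6).

The algorithmic result is asymptotic. The onset of quadratic convergence depends on the instance, and we make no claim about bit complexity or practical speed.

**Conventions.** We assume $n\ge2$. Norms are Frobenius norms. Positive constants $c,K$ may depend on the instance and change from line to line. For matrices, $X_t\asymp Y_t$ means $cY_t\preceq X_t\preceq KY_t$ for small $t>0$. We use semialgebraic choice, and the fact that a semialgebraic function of $t>0$ has a convergent Puiseux expansion at $0$ [14].

## 2. The weight matrix

Let $\mathcal P\subseteq\mathbb S^n$ be an affine space containing a positive definite matrix, and let $V$ be its direction space. Let $r$ be a nonconstant affine map on $\mathcal P$, and let $L\subsetneq V$ be the kernel of its linear part. Assume
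$$\mathcal S=\{X\in\mathcal P: X\succeq0,\ r(X)=0\}\neq\emptyset .$$
Fix $X^\circ\in\mathcal S$ and $R>\operatorname{tr}X^\circ$, and put
$$N_t=\{X\in\mathcal P: X\succeq0,\ \operatorname{tr}X\le R,\ \|r(X)\|\le t\}.$$
For an LMI, take $\mathcal P=\mathbb S^n$ and $r(X)=\mathcal AX-b$. For an SDP, let $\mathcal P$ be given by the equality constraints and let $r$ be the objective gap.

Let $W$ be symmetric with eigenvalues $0\le w_1\le\dots\le w_n\le1$. In an orthonormal eigenbasis of $W$, give entry $(i,j)$ the *degree* $(w_i+w_j)/2$. Let $\Omega$ consist of these degrees together with $0$ and $1$. Write $H^{[\omega]}$ for the part of $H$ of degree $\omega$. The largest $\omega$ with $H^{[\omega]}\ne0$ is $\deg H$, and the corresponding part is the *leading part* of $H$. Set $\deg 0=0$ and
$$\sigma_t(H)=t^{-W/2}Ht^{-W/2}=\sum_{\omega\in\Omega} t^{-\omega}H^{[\omega]}.$$

**Theorem 1.** There is a unique symmetric $W$ with spectrum in $[0,1]$ such that, for small $t$,
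$$\text{every }X\in N_t\text{ satisfies }X\preceq Kt^W,\quad\text{and some }X\in N_t\text{ satisfies }X\succeq ct^W. \tag{1}$$
This *weight matrix* is characterized by the following two conditions, and so does not depend on $R$.

- **(A)** There are matrices $X_\omega$ $(\omega\in\Omega)$ with $\deg X_\omega\le\omega$ and $\sum_\omega X_\omega^{[\omega]}\succ0$, where $X_0\in\mathcal S$, $X_\omega\in L$ for $0<\omega<1$, and $X_1\in V$.
- **(B)** No $H\in L$ of positive degree has a positive semidefinite leading part.

Every eigenvalue of $W$ in $(0,1)$ is the midpoint of two distinct eigenvalues. The eigenvalues are rational, and their least common denominator $\rho$ is at most $2^{n-2}$.

Call a basis $(H_k)$ of a subspace $U\subseteq\mathbb S^n$ *adapted* if, for every $\omega$, its members of degree at most $\omega$ span $\{H\in U:\deg H\le\omega\}$. Put $\omega_k=\deg H_k$. The leading parts of an adapted basis are linearly independent.

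**Lemma 1.** (i) If $H=\sum_k\xi_kt^{\omega_k}H_k$, then $\|\xi\|\le K\|\sigma_t(H)\|$ for small $t$.

(ii) Let $Y_t$ lie in an affine space with direction space $U$, and let $\sigma_t(Y_t)\to M$ along a sequence $t\to0$. Then $M=\sum_\omega X_\omega^{[\omega]}$, where $\deg X_\omega\le\omega$, $X_0=\lim Y_t$, and $X_\omega\in U$ for $\omega>0$.

*Proof.* The matrices $t^{\omega_k}\sigma_t(H_k)$ converge to the leading parts, which are independent. This gives (i). In (ii), we have $Y_t\to M^{[0]}=:X_0$. Apply (i) to $Y_t-X_0$, take a cluster point of $\xi$, and group the terms by degree. ∎

*Proof of Theorem 1.* **Existence.** Let $Z(t)$ maximize the determinant on $N_t$. It is positive definite and semialgebraic in $t$. Optimality gives $\operatorname{tr}(Z(t)^{-1}X)\le n$ for $X\in N_t$, hence $X\preceq nZ(t)$. Since $N_{t/2}\subseteq N_t$ and $\frac12(X^\circ+Z(t))\in N_{t/2}$, we obtain
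$$Z(t/2)\asymp Z(t). \tag{2}$$
Mixing $X^\circ$ with a positive definite point of $\mathcal P$ shows that $Z(t)\succeq ctI$. Also $Z(t)\preceq RI$.

For $v\neq0$, we therefore have $v^TZ(t)v\asymp t^{\nu(v)}$ with $\nu(v)\in[0,1]$. The sets $\{v:\nu(v)\ge a\}\cup\{0\}$ are nested subspaces. Split this flag orthogonally, and let $W$ act on each piece by the corresponding value of $\nu$. Every eigenvector $v$ of $W$ with eigenvalue $w$ then has $\nu(v)=w$.

The matrix $\sigma_t(Z(t))$ is positive definite with bounded diagonal. Being semialgebraic, it converges to some $M\succeq0$. By (2), $M$ and $2^{-W/2}M2^{-W/2}$ have the same kernel, so $\ker M$ is invariant under $2^{W/2}$. If $\ker M\ne0$, it contains an eigenvector $v$ of $W$, with eigenvalue $w$ say. Then $v^TZ(t)v=o(t^w)$, a contradiction. Hence $M\succ0$ and $Z(t)\asymp t^W$, which proves (1).

Conversely, (1) forces $Z(t)\asymp t^W$. This determines the flag and its weights, and hence $W$.

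**(1) implies (A) and (B).** Let $Y_t=\frac12(X^\circ+Z(t))$. Then
$$Y_t\asymp t^W,\qquad \operatorname{tr}Y_t\le R-c,\qquad \|r(Y_t)\|\le t/2. \tag{3}$$
Write $Y_t=Y_t'+tJ_t$ with $r(Y_t')=0$ and $J_t\in V$ bounded. Pass to a sequence on which $J_t$ and $\sigma_t(Y_t)$ converge. Apply Lemma 1(ii) to $Y_t'$ and add $\lim J_t$ to $X_1$. This gives (A).

Suppose $H\in L$ has degree $\omega>0$ and a positive semidefinite leading part. Take $\epsilon>0$ smaller than every gap in $\Omega$. Then
$$\sigma_t(Y_t+t^{\omega-\epsilon}H)=\sigma_t(Y_t)+t^{-\epsilon}H^{[\omega]}+o(1)$$
is positive definite and unbounded. By (3), $Y_t+t^{\omega-\epsilon}H\in N_t$ for small $t$, contradicting (1).

**(A) and (B) imply (1).** The matrix $\sum_\omega t^\omega X_\omega\in\mathcal P$ is $\asymp t^W$ and has residual $O(t)$. A fixed convex combination of it with $X^\circ$ lies in $N_t$. This is the lower bound.

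If the upper bound fails, there are $Z_t\in N_t$, along a sequence $t\to0$, with $\lambda_t=\|\sigma_t(Z_t)\|\to\infty$ and $\sigma_t(Z_t)/\lambda_t\to Z$. Here $Z\succeq0$, $Z\ne0$ and $Z^{[0]}=0$. Write $Z_t=X_0+H_t+O(t)$ with $H_t\in L$. Then $\sigma_t(H_t/\lambda_t)\to Z$. By Lemma 1(ii), the leading part of $Z$ is the leading part of an element of $L$ of positive degree. It equals $\lim t^{\deg Z}\sigma_t(Z)\succeq0$, contradicting (B).

**Arithmetic.** Suppose an eigenvalue $w\in(0,1)$ is not a midpoint of two distinct eigenvalues. Then $X_w^{[w]}$ is a diagonal block of the positive definite matrix in (A), contradicting (B).

Let $a\in\mathbb R^k$ list the distinct eigenvalues in $(0,1)$. If $k\geq1$, the midpoint rule forces the extreme eigenvalues to be $0$ and $1$, so $k\le n-2$. The midpoint relations read $(2I-2\Pi)a=\beta$, where $\beta$ is integral and $\Pi$ has entries in $\{0,\frac12\}$. Here $\Pi$ is the transition matrix of a walk killed at $0$ and $1$. Every state can reach $0$ by stepping down, so $\Pi$ has spectral radius less than $1$. Thus
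$$0<\det(2I-2\Pi)=2^k\exp\Big(-\sum_{j\ge1}\operatorname{tr}(\Pi^j)/j\Big)\le2^k.$$
Cramer's rule completes the proof. ∎

Finite sets obeying such a midpoint rule are Reznick's *mediated sets* [15]. Related stochastic structure appears in tropical spectrahedra [16].

**Example.** Every mediated set occurs. Let $0=w_1<\dots<w_n=1$, with $2w_i=w_{j(i)}+w_{k(i)}$ and $j(i)<i<k(i)$ for $1<i<n$. Consider the LMI
$$X\succeq0,\quad \operatorname{tr}X=1,\quad X_{nn}=0,\quad X_{ii}=nX_{j(i)k(i)}\quad(1<i<n). \tag{4}$$
Its weight matrix is $\operatorname{diag}(w)$. To check (A), use matrix units and take
$$X_0=E_{11},\qquad X_1=E_{nn}-E_{11},\qquad X_{w_i}=E_{ii}-E_{11}+\tfrac1n(E_{j(i)k(i)}+E_{k(i)j(i)}),$$
with all other $X_\omega=0$. The leading parts sum to a strictly diagonally dominant matrix with unit diagonal.

To check (B), note that a positive semidefinite leading part of positive degree has exactly one nonzero diagonal entry, at some index $1<i<n$. By (4), its $(j(i),k(i))$ entry is also nonzero, which is impossible.

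The same verification applies to the SDP that minimizes $X_{nn}$ subject to the other constraints of (4). This SDP is primal–dual strictly feasible. The weights $0,2^{-(n-2)},\dots,\frac12,1$, a version of Sturm's example, attain $\rho=2^{n-2}$.

## 3. The exact exponent

Using the degrees defined by the weight matrix, put
$$\gamma=\min\big(\{\deg H: H\in L,\ \deg H>0\}\cup\{1\}\big).$$

**Theorem 2.**

(a) $\max_{X\in N_t}\operatorname{dist}(X,\mathcal S)\asymp t^\gamma$. The same holds with $\operatorname{aff}\mathcal S$ in place of $\mathcal S$.

(b) Let the columns of $U$ be an orthonormal basis for the kernel of a maximum-rank point of $\mathcal S$. Then $\gamma=1$ if and only if
$$H\in L,\quad U^THU\succeq0\quad\Longrightarrow\quad HU=0. \tag{5}$$

(c) The values taken by $\gamma$ are exactly $1$ and the rationals in $(0,\frac12]$.

Condition (5) is a form of Pataki's condition for well-behaved semidefinite systems [17].

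*Proof.* (a) Let $X\in N_t$. Then $X=X_0+H+O(t)$ with $H\in L$, and $\sigma_t(H)$ is bounded by (1). By Lemma 1(i), $X=Y+O(t^\gamma)$, where $Y\in X_0+L$ has degree $0$. Thus $Y$ is supported on $\ker W$, and its eigenvalues are at least $-Kt^\gamma$. Since $X_0$ is positive definite on $\ker W$, we have $(1-\theta)Y+\theta X_0\in\mathcal S$ for some $\theta=O(t^\gamma)$. This proves the upper bound.

For the lower bound, note that every point of $\mathcal S$ has degree $0$: mix it with $X^\circ$ and apply (1). If $\gamma<1$, choose $H\in L$ of degree $\gamma$. If $\gamma=1$, choose $H\in V\setminus L$. In both cases $H$ is not parallel to $\operatorname{aff}\mathcal S$. By (3), both matrices $Y_t\pm ct^\gamma H$ lie in $N_t$ if $c$ is small. One of them is at distance at least $c't^\gamma$ from $\operatorname{aff}\mathcal S$.

(b) An eigenvalue $w\in(0,1)$ gives $\gamma\le\deg X_w=w$. So $\gamma=1$ forces $W$ to be a projector, and then $W=UU^T$. Condition (B) excludes a nonzero $U^THU\succeq0$, and $\gamma=1$ excludes degree $\frac12$. This gives (5).

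Conversely, assume (5). Then $W=UU^T$ satisfies (B), and $L$ has no element of degree $\frac12$. Condition (A) holds with $X_0$ of maximum rank and $X_0+X_1$ a positive definite point of $\mathcal P$. Hence $\gamma=1$.

(c) Suppose $W$ has eigenvalues in $(0,1)$. The least of them is the midpoint of $0$ and another eigenvalue, so $\gamma\le\frac12$. If there are none, then $\gamma\in\{\frac12,1\}$.

Given a rational $g\in(0,\frac12]$ with denominator $q$, use (4) with the mediated set $\{0\}\cup\{g,g+\frac1q,\dots,1\}$. Add the equations $X_{1j}=0$ for $0<w_j<2g$. Conditions (A) and (B) are preserved. Every positive degree in $L$ is now at least $g$, and $\deg X_g=g$. So $\gamma=g$. Strictly feasible LMIs give $\gamma=1$. ∎

Sturm's exponent can be exponentially smaller than $\gamma$. In (4), take equally spaced weights, $j(i)=i-1$ and $k(i)=i+1$. The entry $X_{12}$ is free, so $\gamma=1/(2n-2)$. The singularity degree, however, is $n-1$. Indeed, a facial reduction certificate on the leading $k\times k$ block has zero $(1,1)$ entry. This successively forces its diagonal entries $2,\dots,k-1$ to vanish, so each step removes only one index.

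## 4. The central path

In Sections 4–6 we consider
$$p^*=\min\{\langle C,X\rangle: X\in\mathcal P,\ X\succeq0\}.$$
The dual slack matrices form the affine space $\mathcal D=C+V^\perp$. We assume that $\mathcal P$ and $\mathcal D$ both contain positive definite matrices, and that the objective is not constant on $\mathcal P$.

The central path consists of the unique positive definite pairs $(X(\mu),S(\mu))\in\mathcal P\times\mathcal D$ with $X(\mu)S(\mu)=\mu I$. The matrix $X(\mu)$ minimizes $\langle C,X\rangle/\mu-\log\det X$ on $\mathcal P$ and has objective gap at most $n\mu$ [18].

Let $W$ be the weight matrix for $r(X)=\langle C,X\rangle-p^*$, and work in coordinates where $W=\operatorname{diag}(w)$. Sublevel sets are bounded, so we may take $R$ large enough that the trace constraint is redundant for small $t$.

**Theorem 3.** Put $s=\mu^{1/(2\rho)}$. For small $\mu$,
$$X(\mu)=\mu^{W/2}M(s)\,\mu^{W/2},$$
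where $M$ is analytic at $0$ and $M_0:=M(0)\succ0$. For a positive integer $q$, the path $u\mapsto(X(u^q),S(u^q))$ is analytic at $0$ if and only if $\rho$ divides $q$.

*Proof.* We have $X(\mu)\in N_{n\mu}$. For $X\in N_\mu$,
$$\operatorname{tr}(X(\mu)^{-1}X)=n+\langle C,X-X(\mu)\rangle/\mu\le n+1.$$
By (1), these two facts give $X(\mu)\asymp\mu^W$.

Take an adapted basis $(H_k)_{k\ge1}$ of $L$. Add $H_0\in V$ with $\langle C,H_0\rangle=1$, and set $\omega_0=1$. Each $G_k(s)=\mu^{\omega_k}\sigma_\mu(H_k)$ is a polynomial in $s$. Write
$$M=\sigma_\mu(X(\mu))=X_0+\sum_{k\ge0}\xi_kG_k(s).$$
Here $0\le\xi_0\le n$, and the other coefficients are bounded by Lemma 1(i). The barrier optimality conditions become
$$\langle M^{-1},G_0(s)\rangle=1,\qquad\langle M^{-1},G_k(s)\rangle=0\quad(k\ge1). \tag{6}$$

A cluster point of $\xi$ solves (6) at $s=0$, with $M\succ0$. The $G_k(0)$ with $k\ge1$ are independent, and (6) shows that $G_0(0)$ lies outside their span. The Jacobian of (6) in $\xi$ is therefore the negative of a nonsingular Gram matrix. The implicit function theorem gives an analytic solution $\xi(s)$. For $s>0$ it describes the central path, by uniqueness.

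The matrices $\hat X(s)=s^{\rho W}M(s)s^{\rho W}$ and $\hat S(s)=s^{2\rho}\hat X(s)^{-1}$ are analytic at $0$. By analytic continuation, they also lie in $\mathcal P$ and $\mathcal D$ for small $s<0$. There they are positive definite with product $|s|^{2\rho}I$. Uniqueness shows that they are even in $s$, and hence analytic in $s^2=\mu^{1/\rho}$.

Conversely, $X_{ii}(u^q)\asymp u^{qw_i}$, so analyticity forces every $qw_i$ to be an integer. ∎

## 5. A Lipschitz error bound after lifting

We enlarge the optimality system by including the eigenbasis of $W$ among the unknowns. The enlarged system depends only on the data and on the eigenvalues $w$.

The unknown is $z=(Q,(X_\omega,S_\omega)_{\omega\in\Omega})$. Here $Q\in\mathbb R^{n\times n}$, the matrix $X_\omega\in\mathbb S^n$ is supported on entries of degree at most $\omega$, and $S_\omega\in\mathbb S^n$ is supported on entries of degree at least $\omega$. The equations are
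$$\begin{gathered}Q^TQ=I,\\ QX_0Q^T\in\mathcal P,\qquad QX_\omega Q^T\in V\quad(\omega>0),\\ QS_1Q^T\in\mathcal D,\qquad QS_\omega Q^T\in V^\perp\quad(\omega<1).\end{gathered} \tag{7}$$
Express each membership by its orthogonal residual, and write (7) as $\Phi(z)=0$. Then $\Phi$ is a polynomial map of degree at most three in $O(n^4)$ variables.

Let $\mathcal M$ be the set of zeros of $\Phi$ with $QW=WQ$. Call $z\in\mathcal M$ *central* if
$$\sum_\omega X_\omega^{[\omega]}=Q^TM_0Q,\qquad\sum_\omega S_\omega^{[\omega]}=Q^TM_0^{-1}Q.$$

**Theorem 4.** Central zeros exist. Near each of them,
$$\operatorname{dist}(z,\mathcal M)\le K\|\Phi(z)\|, \tag{8}$$
and every zero of $\Phi$ gives an optimal pair $(QX_0Q^T,\,QS_1Q^T)$.

*Proof.* Apply Lemma 1(ii) to $X(\mu)$ with the matrix $W$. Apply it also to $S(\mu)=\mu^{(I-W)/2}M(s)^{-1}\mu^{(I-W)/2}$ with the matrix $I-W$. This produces a central zero with $Q=I$.

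The zeros with $Q=I$ form an affine space. Conjugation by an orthogonal matrix commuting with $W$ preserves degrees. So $\mathcal M$ is a smooth manifold, parametrized by $(Q,(Q^TX_\omega Q,Q^TS_\omega Q)_\omega)$, where $Q$ is such an orthogonal matrix and $(X_\omega,S_\omega)_\omega$ lies in that affine space.

Let $z^*$ be central. After an orthogonal change of coordinates fixing $W$, its $Q$-component is $I$. We claim that $\ker\Phi'(z^*)$ is the tangent space of $\mathcal M$ at $z^*$. A kernel vector $(N,(\dot X_\omega,\dot S_\omega)_\omega)$ satisfies $N^T=-N$ and
$$A_\omega:=NX_\omega+X_\omega N^T+\dot X_\omega\in V,\qquad B_\omega:=N^TS_\omega+S_\omega N-\dot S_\omega\in V^\perp .$$
If $N$ commutes with $W$, the parametrization shows that this vector is tangent to $\mathcal M$.

Suppose $N$ does not commute with $W$. Since $N$ is skew,
$$\alpha=\max\{(w_i-w_j)/2:N_{ij}\ne0\}>0.$$
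Put $D=t^{W/2}$. As $t\to0$, we have $t^\alpha D^{-1}ND\to E$, where $E$ is nonzero and strictly triangular. The support conditions and centrality give
$$D^{-1}\Big(\sum t^\omega X_\omega\Big)D^{-1}\to M_0,\qquad D\Big(\sum t^{-\omega}S_\omega\Big)D\to M_0^{-1}.$$
The same expressions formed from $\dot X_\omega$ and $\dot S_\omega$ stay bounded. With $J=EM_0+M_0E^T$, it follows that
$$t^\alpha D^{-1}\Big(\sum t^\omega A_\omega\Big)D^{-1}\to J,\qquad t^\alpha D\Big(\sum t^{-\omega}B_\omega\Big)D\to M_0^{-1}JM_0^{-1}.$$
The two left sides are orthogonal for every $t$. Hence $\|M_0^{-1/2}JM_0^{-1/2}\|^2=0$, which says that $M_0^{-1/2}EM_0^{1/2}$ is skew-symmetric. This matrix is also nilpotent, so it is zero. This contradiction proves the claim.

If (8) failed, there would be $z_k\to z^*$ with $\|\Phi(z_k)\|=o(\operatorname{dist}(z_k,\mathcal M))$. Let $\bar z_k$ be a nearest point of $\mathcal M$. A cluster point of $(z_k-\bar z_k)/\|z_k-\bar z_k\|$ would be a unit normal vector in $\ker\Phi'(z^*)$, contradicting the claim.

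Finally, near $z^*$ the matrix $X_0$ is positive definite on the weight-$0$ block and zero elsewhere. The same holds for $S_1$ on the weight-$1$ block. A zero of $\Phi$ therefore gives a feasible complementary pair. ∎

## 6. Quadratic convergence

As usual in local convergence theory, we use exact real arithmetic. We allow symmetric eigendecompositions, logarithms and real powers, and assume that a starting point near the central path is given.

**Theorem 5.** There is an algorithm with the following properties on every primal–dual strictly feasible SDP. It needs no further information about the instance, and each step costs $\operatorname{poly}(n)$ operations. After finitely many steps, every step outputs a strictly feasible pair $(X^j,S^j)$ with
$$\tfrac14nt_j\le\langle X^j,S^j\rangle\le\tfrac94nt_j,\qquad t_{j+1}=t_j^2,\qquad t_0\le\tfrac12.$$
In particular, it reaches duality gap $\varepsilon$ in $\log_2\log(1/\varepsilon)+K$ steps.

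Alternating its steps with those of a standard short-step method also retains that method's worst-case iteration bound, up to a factor of two.

For $P\succ0$ and $t>0$, define
$$\delta(P,t)^2=\min_{X\in\mathcal P}\|P^{-1/2}XP^{-1/2}-I\|^2+\min_{S\in\mathcal D}\|t^{-1}P^{1/2}SP^{1/2}-I\|^2.$$
These are linear least-squares problems. If $\delta(P,t)\le\frac12$, their minimizers are strictly feasible and satisfy $nt/4\le\langle X,S\rangle\le9nt/4$.

**Algorithm.** Follow the central path by a short-step method. Once $\mu\le e^{-2}$, make the following attempt each time $\mu$ is halved. Put $\lambda=1/\log(1/\mu)$.

1. *Center.* Use Newton steps to find $P$ with $\|X(\mu)^{-1/2}PX(\mu)^{-1/2}-I\|\le\mu$, as certified by the Newton decrement [18].

2. *Estimate the weights.* Let $T$ be the projection of $P$ onto $V$ in the inner product $\operatorname{tr}(P^{-1}HP^{-1}H')$. Solve $BP+PB=2T$ and write $B=\hat Q\operatorname{diag}(\beta)\hat Q^T$, with $\hat Q$ orthogonal and $\beta$ nondecreasing. Using continued fractions, round each $\beta_i$ to a nearest fraction $\hat w_i\in[0,1]$ with denominator at most $2^n$. Put
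$$\hat W=\operatorname{diag}(\hat w),\qquad\hat M=\mu^{-\hat W/2}\hat Q^TP\hat Q\,\mu^{-\hat W/2}.$$

3. *Initialize.* Form $\Phi$ using $\hat w$. Fix $Q=\hat Q$, $X_\omega^{[\omega]}=\hat M^{[\omega]}$ and $S_\omega^{[\omega]}=(\hat M^{-1})^{[\omega]}$. Choose the remaining entries of $z$ to minimize $\|\Phi(z)\|^2+\lambda^2\|z\|^2$, which is a linear least-squares problem. Call the result $z_0$.

4. *Iterate.* For $j=0,1,\dots$, let $Q_j$ be the $Q$-component of $z_j$, and put
$$t_j=\lambda^{2^j},\qquad P_j=Q_j\,t_j^{\hat W/2}\hat M\,t_j^{\hat W/2}Q_j^T.$$
If $P_j$ is singular or $\delta(P_j,t_j)>\frac12$, abandon the attempt. Otherwise output the two minimizers defining $\delta(P_j,t_j)$, and take the Levenberg–Marquardt step
$$z_{j+1}=z_j+\arg\min_d\big\{\|\Phi(z_j)+\Phi'(z_j)d\|^2+\|\Phi(z_j)\|^2\|d\|^2\big\},$$
with $d=0$ if $\Phi(z_j)=0$.

The algorithm is equivariant under orthogonal changes of coordinates, so we may analyze it with $W$ diagonal.

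**Lemma 2.** For small $\mu$, we have $\hat W=W$. Moreover, there is an orthogonal $Q_\mu$ commuting with $W$ such that
$$\hat Q=Q_\mu+O(s),\qquad\hat M=Q_\mu^TM_0Q_\mu+O(s).$$

*Proof.* Put $D=\mu^{W/2}$ and $\tilde P=\sigma_\mu(P)=M(s)+O(\mu)$. Then $D^{-1}P^{1/2}$ and its inverse are bounded.

Differentiating $\mu X(\mu)^{-1}\in\mathcal D$ shows that $T=\mu X'(\mu)$ when $P=X(\mu)$. In general, $\sigma_\mu(T)$ is the projection of $\tilde P$ onto $\sigma_\mu(V)$ in the inner product defined by $\tilde P$. Near $M_0$, this projection is Lipschitz in $\tilde P$, uniformly over subspaces. Theorem 3 therefore gives
$$\sigma_\mu(T)=\tfrac12(W\tilde P+\tilde PW)+O(s).$$
Thus $E=T-\frac12(WP+PW)$ satisfies $P^{-1/2}EP^{-1/2}=O(s)$.

We have $(B-W)P+P(B-W)=2E$. In an eigenbasis of $P$, with eigenvalues $\pi_i$, this reads
$$\big(P^{-1/2}(B-W)P^{1/2}\big)_{ij}=\frac{2\pi_j}{\pi_i+\pi_j}\big(P^{-1/2}EP^{-1/2}\big)_{ij}.$$
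Consequently
$$D^{-1}BD=W+O(s). \tag{9}$$
Since $B-W$ is symmetric, (9) also gives $B=W+O(s)$. By the denominator bound in Theorem 1, the rounding is eventually exact.

Partition $\hat Q$ into blocks $\hat Q_{ba}$ indexed by the distinct eigenvalues of $W$. Let $\Pi_a$ be the eigenprojector of $W$ for $a$, and $\hat\Pi_a$ the spectral projector of $B$ for its eigenvalues near $a$. Integrating resolvents around $a$ gives
$$\hat\Pi_a=\Pi_a+O(s),\qquad D^{-1}\hat\Pi_aD=\Pi_a+O(s).$$
The $(a,b)$ block of $\hat\Pi_a$ is $\hat Q_{aa}\hat Q_{ba}^T$. Hence $\hat Q_{aa}$ is within $O(s)$ of an orthogonal matrix. For $b\neq a$, both $\hat Q_{ba}$ and $\mu^{(b-a)/2}\hat Q_{ba}$ are $O(s)$.

Let $Q_\mu$ be block diagonal with these orthogonal blocks. Then $\hat Q=Q_\mu+O(s)$ and $G:=D^{-1}\hat Q^TD=Q_\mu^T+O(s)$. Since $\hat M=G\tilde PG^T$, the lemma follows. ∎

*Proof of Theorem 5.* Every step consists of linear algebra of polynomial size. An attempt that is never abandoned has the asserted rate. Suppose, for a contradiction, that all attempts are abandoned, so that $\mu\to0$.

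Take a fixed central zero with $Q=I$ and conjugate it to one with $Q=Q_\mu$. By Lemma 2, a change of size $O(s)$ makes it a competitor in step 3. This competitor has bounded norm and residual $O(s)=o(\lambda)$. Hence $z_0$ is bounded and $\Phi(z_0)=O(\lambda)$. Along a subsequence of attempts, $z_0$ therefore converges to a central zero $z^*$.

We now use the argument of Yamashita and Fukushima [19]. Put $e_j=\operatorname{dist}(z_j,\mathcal M)$. Near $z^*$, Theorem 4 gives $\|\Phi(z_j)\|\asymp e_j$. The step to a nearest point of $\mathcal M$ has objective value $O(e_j^4)$ in step 4. So the optimal step satisfies $\|d\|=O(e_j)$ and $\|\Phi(z_j+d)\|=O(e_j^2)$. For one constant $K\geq 1$, we obtain
$$e_0\le K\lambda,\qquad\|z_{j+1}-z_j\|\le Ke_j,\qquad e_{j+1}\le Ke_j^2.$$
For small $\mu$, induction shows that all $z_j$ stay within $O(\lambda)$ of $z_0$ and that $e_j\le(K^2\lambda)^{2^j}$.

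Let $\bar Q_j$ be the $Q$-component of a point of $\mathcal M$ nearest to $z_j$. It commutes with $W$, so
$$t_j^{-W/2}Q_jt_j^{W/2}=\bar Q_j+O(e_jt_j^{-1/2}),\qquad e_jt_j^{-1/2}\le(K^2\sqrt\lambda)^{2^j}.$$
Also $\bar Q_j=Q_\mu+O(\lambda)$. By Lemma 2, $\sigma_{t_j}(P_j)\to M_0$ as $\mu\to0$, uniformly in $j$. By Theorem 3, the same holds for $\sigma_{t_j}(X(t_j))$.

Inserting $X(t_j)$ and $S(t_j)$ in the definition of $\delta$ now gives $\sup_j\delta(P_j,t_j)\to0$. So late attempts in the subsequence are never abandoned, a contradiction. ∎

**Remark.** Steps 1 and 2 already give a superlinear predictor, without lifting. By (9) and Duhamel's formula,
$$s^{-W/2}D^{-1}s^{B/2}D=I+O(\sqrt s\log(1/s)).$$
Hence $\delta(s^{B/2}Ps^{B/2},\,s\mu)\to0$. A single step along the curve $\theta\mapsto\theta^{B/2}P\theta^{B/2}$ therefore reduces $\mu$ to $\mu^{1+1/(2\rho)}$.

## 7. Nuclear-norm regularization

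As in [1], let
$$F(X)=f(X)+\|X\|_*,\qquad f(X)=h(\mathcal AX)+\langle C,X\rangle,$$
where $X$ is a rectangular matrix. The convex function $h$ has open domain and is continuously differentiable there. On compact convex subsets of its domain, it is strongly convex and has Lipschitz gradient. The minimizer set $\mathcal X$ is nonempty and compact. Write
$$e(X)=F(X)-\min F,\qquad d(X)=\operatorname{dist}(X,\mathcal X),\qquad \mathcal R(X)=\operatorname{prox}_{\|\cdot\|_*}(X-\nabla f(X))-X.$$

By [1, Propositions 1 and 10], the quantities $\mathcal AX=\bar y$ and $\nabla f(X)=\bar G$ are constant on $\mathcal X$, the spectral norm of $\bar G$ is at most $1$, and
$$\mathcal X=\{X\in\Gamma:\mathcal AX=\bar y\},\qquad\Gamma=\{U_1ZV_1^T:Z\succeq0\}.$$
Here $U_1,V_1$ contain the singular vectors of $-\bar G$ for the singular value $1$.

Let $\gamma$ be the exponent of the LMI $\mathcal A(U_1ZV_1^T)=\bar y$, $Z\succeq0$. If $Z$ has order at most one, this system is polyhedral and $\gamma=1$. Put $p=2/\gamma$.

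**Theorem 6.**

(a) Near $\mathcal X$,
$$e(X)\ge c\,d(X)^{p},\qquad d(X)\le K\|\mathcal R(X)\|^{\gamma/(2-\gamma)}.$$
If $\gamma<1$, neither exponent can be improved. Thus Tseng's Lipschitz error bound holds if and only if the LMI satisfies (5). When it fails, the optimal exponent is a rational in $(0,\frac13]$, and every such rational occurs.

(b) Let $h(y)=\frac12\|y-b\|^2$, and run the proximal gradient method with a fixed step $0<\tau\le\|\mathcal A\|_{\rm op}^{-2}$. If $\gamma=1$, it converges linearly. If $\gamma<1$, then from every starting point
$$d(X^k)=O\big(k^{-\gamma/(2-2\gamma)}\big),\qquad e(X^k)=O\big(k^{-1/(1-\gamma)}\big).$$
Matching lower bounds hold for a nonempty open set of starting points.

For least squares, Tseng's error bound is therefore necessary, as well as sufficient, for linear convergence from every start. The counterexample in [1] has $W=\operatorname{diag}(0,1)$ and $\gamma=\frac12$, so its exact exponent is $\frac13$.

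*Proof of (a).* We have
$$e(X)=\big[h(\mathcal AX)-h(\bar y)-\langle\nabla h(\bar y),\mathcal AX-\bar y\rangle\big]+\big[\|X\|_*+\langle\bar G,X\rangle\big].$$
Near $\mathcal X$, the first bracket is $\asymp\|\mathcal AX-\bar y\|^2$. The second vanishes on $\Gamma$, and we claim it is at least $c\operatorname{dist}(X,\Gamma)^2$ on bounded sets.

To see this, take a singular value decomposition $X=\sum a_iu_iv_i^T$. The matrix
$$J=\begin{pmatrix}I&\bar G\\ \bar G^T&I\end{pmatrix}\succeq0$$
has kernel $\{(U_1y,V_1y)\}$. Let $\ell_i$ be the distance from $\zeta_i=(u_i,v_i)$ to this kernel. The second bracket equals $\frac12\sum a_i\zeta_i^TJ\zeta_i\ge c\sum a_i\ell_i^2$. Projecting each $\zeta_i$ onto the kernel shows that $\operatorname{dist}(X,\Gamma)\le K\sum a_i\ell_i$. The claim follows by Cauchy–Schwarz.

Projecting $X$ onto $\Gamma$ and applying Theorem 2 now gives $d\le Ke^{\gamma/2}$. Theorem 2 also supplies points $X_t\in\Gamma$ with
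$$d(X_t)\asymp\operatorname{dist}(X_t,\operatorname{aff}\mathcal X)\asymp t^\gamma,\qquad e(X_t)\le Kt^2. \tag{10}$$
So the growth exponent is sharp when $\gamma<1$.

At $X^+=X+\mathcal R(X)$, the function $F$ has a subgradient of norm at most $K\|\mathcal R(X)\|$. By convexity,
$$c\,d(X^+)^p\le e(X^+)\le K\|\mathcal R(X)\|\,d(X^+).$$
This gives the residual bound with exponent $1/(p-1)=\gamma/(2-\gamma)$.

For sharpness, minimize $F(Y)+2e(X_t)\|Y-X_t\|/d(X_t)$ over the closed ball of radius $d(X_t)$ about $X_t$. A minimizer $Y$ satisfies $\|Y-X_t\|\le d(X_t)/2$, so it is interior and $d(Y)\asymp d(X_t)$. Nonexpansiveness of the proximal map gives
$$\|\mathcal R(Y)\|\le\operatorname{dist}(0,\partial F(Y))\le 2e(X_t)/d(X_t)\le Kd(Y)^{p-1}.$$

To realize a given $\gamma\le\frac12$, take the LMI from Theorem 2(c), and let $l_i(X)=0$ be its homogeneous equations. Put
$$F(X)=\tfrac12(\operatorname{tr}X-2)^2+\tfrac12\sum_i l_i(X)^2+\|X\|_*.$$
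Then $E_{11}$ is optimal, $\bar G=-I$, and the associated LMI is the given one. ∎

*Proof of (b).* Write $e_k=e(X^k)$, $d_k=d(X^k)$ and $\Delta_k=X^k-X^{k+1}$. It is standard that the iterates converge to a minimizer and that their distance to each minimizer is nonincreasing. Put
$$g_k=\nabla f(X^k)-\nabla f(X^{k+1}),\qquad v_k=\Delta_k/\tau-g_k\in\partial F(X^{k+1}).$$
Convexity, together with smoothness of $f$, gives
$$e_k-e_{k+1}\ge\langle v_k,\Delta_k\rangle+\frac\tau2\|g_k\|^2=\frac{\|\Delta_k\|^2}{2\tau}+\frac\tau2\|v_k\|^2\ge\|v_k\|\,\|\Delta_k\|. \tag{11}$$
By (a) and convexity, $\|v_k\|\ge c\,e_{k+1}^{1-1/p}$. Thus $e_k-e_{k+1}\ge c\,e_{k+1}^{2-2/p}$. This standard recursion gives linear convergence if $p=2$, and $e_k=O(k^{-p/(p-2)})$ if $p>2$. The upper bounds follow.

For the lower bounds, let $\gamma<1$, so that $p\ge4$. We show that $e/d^p$ stays bounded along suitable runs. The use of this ratio is borrowed from the study of analytic gradient flows [20].

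Choose $\bar X\in\operatorname{ri}\mathcal X$ and $\varrho>0$ such that $\mathcal X$ contains all points of $\operatorname{aff}\mathcal X$ within $2\varrho$ of $\bar X$. Let $\mathcal B$ be the open ball of radius $\varrho$ about $\bar X$. Contract the points (10) toward $\bar X$ by a fixed factor. This shows that, for some $\kappa$, the open set
$$\mathcal O_\epsilon=\{X\in\mathcal B:0<d(X)<\epsilon,\ e(X)<\kappa\,d(X)^p\}$$
is nonempty for every $\epsilon>0$.

*Claim.* There is $\eta\in(0,1]$ such that
$$\|v\|\ge(p-u^\eta)\,e(X)/u \tag{12}$$
whenever $X\in\mathcal B$, $u=d(X)>0$ is small, $e(X)\le4\kappa u^p$ and $v\in\partial F(X)$.

Let $m(u)$ be the infimum of $u\|v\|/e(X)$ over these pairs. It is semialgebraic, so it suffices to show that $\liminf_{u\to0}m(u)\ge p$. Choose semialgebraic $X(u),v(u)$ attaining the infimum to within $u$. Let $Y(u)\in\mathcal X$ be the projection of $X(u)$ onto $\operatorname{aff}\mathcal X$. We have $\|X-Y\|=u$ and $e(X)\asymp u^p$, and $Y$ is bounded. Puiseux expansions therefore give
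$$\|X'-Y'\|\to1,\qquad u\|Y'\|\to0,\qquad \langle v,X'\rangle=\frac{d}{du}e(X(u))=(p+o(1))\frac{e(X)}{u}.$$
Let $v_\parallel$ be the component of $v$ parallel to $\operatorname{aff}\mathcal X$. Since $\langle v,Z-X\rangle\le0$ for all $Z\in\mathcal X$, we have $\varrho\|v_\parallel\|\le u\|v\|$. Hence $\langle v,X'\rangle\le(1+o(1))\|v\|$, which proves the claim.

Start in $\mathcal O_\epsilon$ with $\epsilon$ small. The iterates stay in $\mathcal B$. We show by induction that $d_k>0$ and $q_k:=e_k/d_k^p\le2\kappa$ for all $k$.

Suppose this holds for all $j\le k$. By (11), $\|\Delta_j\|\le Kd_j^{p/2}$. So $d_{j+1}\ge d_j/2$, and $x_j:=d_j/d_{j+1}-1$ lies in $[0,Kd_j]$. In particular, $q_{j+1}\le(1+x_j)^pq_j\le4\kappa$, so (12) applies at $X^{j+1}$. Combining it with (11) and $\|\Delta_j\|\ge d_j-d_{j+1}$ gives
$$e_j/e_{j+1}\ge1+(p-d_j^\eta)x_j.$$
Consequently
$$\log\frac{q_{j+1}}{q_j}\le px_j-\log\big(1+(p-d_j^\eta)x_j\big)\le Kd_j^{\eta-1}(d_j-d_{j+1}).$$
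These bounds sum to at most $K\epsilon^\eta/\eta$, which is less than $\log2$ for small $\epsilon$. This closes the induction.

For large $k$, let $j<k$ be the last index with $d_j>2d_k$. Then $d_j\le4d_k$. By (11) and Cauchy–Schwarz,
$$d_k\le d_j-d_k\le\sum_{i=j}^{k-1}\|\Delta_i\|\le\sqrt{2\tau k\,e_j}\le K\sqrt{k\,d_k^{\,p}}.$$
Thus $d_k\ge ck^{-1/(p-2)}$, and (a) gives $e_k\ge ck^{-p/(p-2)}$. ∎

Nuclear-norm regularized least squares has a standard SDP formulation that is strictly feasible and has a compact optimal set. Its dual is then also strictly feasible. Theorem 5 therefore gives quadratic convergence on all these problems, including those on which proximal gradient is sublinear.
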